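\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[hcentering,vcentering,total={5.9in,8.2in}]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sm}{\setminus}
\newcommand{\wt}{\widetilde}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Aut}{Aut}

\title[Bounded homeomorphism groups]{Bounded homeomorphism groups of manifolds of dimension at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}

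\begin{document}

\begin{abstract}
We show that the identity component of the homeomorphism group of a closed, connected manifold of dimension at least four is coarsely bounded if and only if the manifold has finite fundamental group. This answers a question of Mann and Rosendal in these dimensions. The proof moves the problem into a smoothable piece of the manifold, so the manifold itself need not be smoothable. We deduce that these bounded groups are strongly distorted and have the Bergman property, and we find the quasi-isometry type of the homeomorphism group of every closed, simply-connected 4-manifold.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Homeo_0(M)$ be the group of those homeomorphisms of a closed manifold $M$ which are isotopic to the identity. Subdividing an isotopy writes any element as a product of homeomorphisms which move points by less than $\varepsilon$. The group is \emph{coarsely bounded} if, for each $\varepsilon>0$, the number of factors needed has a bound which does not depend on the element.

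Work of Calegari-Freedman and Cornulier \cite{CF} shows that this holds for spheres. Mann and Rosendal \cite{MR} showed that counting factors gives $\Homeo_0(M)$ a well-defined quasi-isometry type for every compact $M$. They proved that in dimensions at least two this geometry is very large as soon as $\pi_1(M)$ has an element of infinite order, and they raised the question of whether it can be non-trivial when $\pi_1(M)$ is finite. We answer this in all dimensions from four onwards.

\begin{thm}[Boundedness]\label{thm:main}
Let $M$ be a closed, connected, topological manifold of dimension $n\geq 4$. Then $\Homeo_0(M)$ is coarsely bounded if and only if $\pi_1(M)$ is finite.
\end{thm}

The content of the theorem is the `if' direction. As far as we know, spheres were the only closed manifolds for which coarse boundedness had been established. New examples include $S^2\times S^2$, $\mathbb{CP}^2$, $\mathbb{RP}^4$ and the non-smoothable $E_8$-manifold.

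The proof has two halves. We show that when $\pi_1(M)$ is finite every conjugacy class of $\Homeo_0(M)$ is a bounded subset. We combine this with the following result, which holds for any fundamental group.

\begin{thm}[Invariant norms]\label{thm:norms}
Let $M$ be a closed, connected, topological manifold of dimension $n\geq 4$. Then every conjugation-invariant norm on $\Homeo_0(M)$ is bounded.
\end{thm}

Theorem~\ref{thm:main} has consequences for $\Homeo_0(M)$ as an abstract group.

\begin{cor}[Distortion]\label{cor:distortion}
Let $M$ be as in Theorem~\ref{thm:main}, with $\pi_1(M)$ finite. There is a constant $C$ such that, for every sequence $f_1,f_2,\dots$ in $\Homeo_0(M)$, there is a finite subset of $\Homeo_0(M)$ in which each $f_i$ is a word of length at most $Ci$.

Hence every element of infinite order is distorted. Furthermore, every isometric action of $\Homeo_0(M)$ on a metric space, continuous or not, has bounded orbits.
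\end{cor}

The first assertion says that the group is \emph{strongly distorted} \cite{LRM}, and the last is the \emph{Bergman property}. We can also describe the geometry of the full homeomorphism group.

\begin{cor}\label{cor:qi}
Let $M$ be as in Theorem~\ref{thm:main}, with $\pi_1(M)$ finite and $\pi_0\Homeo(M)$ finitely generated. Then $\Homeo(M)\to\pi_0\Homeo(M)$ is a quasi-isometry. In particular, if $X$ is a closed, simply-connected 4-manifold with intersection form $\lambda_X$, then $\Homeo(X)$ is quasi-isometric to the arithmetic group $\Aut(H_2(X),\lambda_X)$.
\end{cor}

\begin{remark}
We repeatedly use that homotopic arcs are isotopic, and so our method says nothing about 3-manifolds with finite fundamental group. In dimension two the analogue of Theorem~\ref{thm:norms} is false, by Bowden-Hensel-Webb \cite{BHW}.
\end{remark}

\subsection{Background}
Edwards and Kirby \cite{EK} proved that every element of $\Homeo_0(M)$ is a product of homeomorphisms supported in balls. There are two ways to count the factors.

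If the balls must belong to a fixed finite cover, one obtains the metric of Mann-Rosendal, which fits into Rosendal's coarse geometry of Polish groups \cite{Ros}. For many surfaces Militon \cite{Mil} related this count to the diameter of the image of a fundamental domain in the universal cover. Such a diameter always gives a lower bound, but it carries no information when $\pi_1(M)$ is finite.

If arbitrary balls are allowed, one obtains a smaller norm, which is conjugation-invariant. For diffeomorphism groups, Burago-Ivanov-Polterovich \cite{BIP} and Tsuboi \cite{Ts1,Ts2} proved boundedness results for such norms on closed smooth manifolds of dimension other than two and four. Theorem~\ref{thm:norms} is a topological counterpart of their results which includes dimension four and non-smoothable manifolds. By itself it does not imply Theorem~\ref{thm:main}, since an arbitrary ball can be embedded in a very complicated way.

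\subsection{Outline}
One step of our proof follows the work of Galvin and Nonino \cite{GN} on topological pseudo-isotopies. Building on Burghelea-Lashof-Rothenberg and Pedersen \cite{BLR}, they move a topological problem into a handle skeleton of low index and then apply smooth theory there. The skeleton is smoothable even when the manifold is not \cite[\S3]{GN}. Where a generic one-parameter family is needed, they do without a topological Cerf theory by assembling the family from explicit births and deaths \cite[\S5]{GN}. We use such a skeleton to smooth arcs, and our families of discs resemble their families. Our task is to carry out each reduction below at a cost which is independent of the homeomorphism.

We first show that any finite collection of arcs can be moved into one fixed ball at bounded cost. We push the arcs into a smoothable skeleton, smooth them, and move them onto a fixed finite graph which comes from the universal cover. This is an ambient version of the one-dimensional case of the theorem of Calder-Siegel on the width of homotopies \cite{CS}. Next we observe that a homeomorphism which pushes along a family of parallel arcs splits into a fixed number of factors supported in thin tubes, where the tubes can be as thin as we like. It follows that its conjugacy class is bounded, and by simplicity so is every other conjugacy class.

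To prove Theorem~\ref{thm:norms} we remove the handles of $M$ one at a time, until we reach a skeleton which can be displaced from itself. There a result of \cite{BIP} applies. In the middle dimensions a moving cocore cannot be kept away from a fixed one. We approximate its motion by a sequence of standard births and deaths of intersections, and reorder these so that all births come first. The reordering is modelled on Quinn's treatment of finger and Whitney moves \cite{Q86}. In odd dimensions it resembles the treatment of crossings for 3-manifolds in \cite{BIP}.

\subsection{Organisation}
Section~\ref{sec:background} sets up notation and states the results that we quote. Section~\ref{sec:arcs} deals with arcs and Section~\ref{sec:classes} with conjugacy classes. In Section~\ref{sec:families} we study one-parameter families of discs. We prove Theorems~\ref{thm:norms} and~\ref{thm:main} in Section~\ref{sec:proofs}, and the corollaries in Section~\ref{sec:applications}.

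\section{Background notions}\label{sec:background}

From now on $M$ is a closed, connected, topological manifold of dimension $n\geq4$ with a fixed metric. We write $G:=\Homeo_0(M)$ and give it the uniform topology. For an open set $W\subset M$, let $G(W)\subset G$ be the group of time-one maps of compactly supported isotopies of $W$. A \emph{ball} is the image of the open unit ball under an open embedding $\R^n\to M$. If $B$ is a ball then, by the Alexander trick, $G(B)$ consists of all homeomorphisms supported in $B$.

\subsection{Fragmentation and norms}

\begin{thm}[Edwards-Kirby \cite{EK}, Anderson \cite{An}, Fisher \cite{Fi}]\label{thm:EK}
Let $W\subset M$ be open.
\begin{enumerate}[(i)]
\item For any open cover $\{O_i\}$ of $W$, the groups $G(O_i)$ generate $G(W)$. If $O_1,\dots,O_m$ is an open cover of $M$, then $G(O_1)\cdots G(O_m)$ is a neighbourhood of the identity in $\Homeo(M)$.
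\item Let $h_t$ be a compactly supported isotopy of $W$, let $Z$ be closed in $W$, and let $O\subset W$ be an open set containing every $h_t(Z)$. Then some isotopy with compact support in $O$ agrees with $h_t$ near $Z$.
\item The group $G(W)$ is perfect, and $G$ is simple.
\end{enumerate}
\end{thm}

A \emph{norm} on $G$ is a function $\nu\colon G\to[0,\infty)$ which vanishes exactly at $\Id$ and satisfies $\nu(f^{-1})=\nu(f)$ and $\nu(fg)\leq\nu(f)+\nu(g)$.

\begin{definition}[Fragmentation norm]
Fix a cover of $M$ by balls $B_1,\dots,B_m$. For $f\in G$, let $|f|$ be the word length of $f$ in the generating set $G(B_1)\cup\dots\cup G(B_m)$.
\end{definition}

\begin{lem}\label{lem:basic}
The norm $|\cdot|$ is bounded on a neighbourhood of $\Id$, and on $G(B)$ for each fixed ball $B$. It is bounded on $G$ if and only if $G$ is coarsely bounded.
\end{lem}

\begin{proof}
The first claim is Theorem~\ref{thm:EK}(i). It shows that if $G$ is coarsely bounded then $|\cdot|$ is bounded.

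Let $\mathcal U$ be a symmetric neighbourhood of $\Id$. A single element of $G$ which shrinks $B$ conjugates all of $G(B)$ into $\mathcal U$, and this gives the second claim. Since $G$ is connected, it is generated by $\mathcal U$. So each $G(B_i)$ lies in some power of $\mathcal U$, and if $|\cdot|$ is bounded then $G$ itself is a power of $\mathcal U$.
\end{proof}

The following is the special case of \cite[Theorem 2.2]{BIP} that we need.

\begin{thm}[Burago-Ivanov-Polterovich]\label{thm:BIP}
Let $\nu$ be a conjugation-invariant norm on $G$, let $L\subset G$ be a subgroup, and let $\psi\in G$. If the subgroups $\psi^iL\psi^{-i}$, for $i\geq0$, commute pairwise, then $\nu\leq14\nu(\psi)$ on $[L,L]$.
\end{thm}

\subsection{Transversality and smoothing}

Let $P$ and $Q$ be locally flat submanifolds of a manifold $Y$. Assume that all three have empty boundary, that $P$ and $Q$ are closed subsets, and that $Q$ has a chosen product neighbourhood $Q\times\R^j$. We say that $P$ is \emph{transverse} to $Q$ near $D\subset Q$ if, in a neighbourhood of $D$, it coincides with $J\times\R^j$ for a locally flat submanifold $J$ of $Q$. When $\dim P+\dim Q<\dim Y$ this means that $P$ misses $D$.

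\begin{thm}[Kirby-Siebenmann {\cite[Essay III, \S1]{KS}}, Quinn \cite{Q88}]\label{thm:transversality}
Let $C\subset D\subset Q$ be closed sets with $P\cap D$ compact, and suppose that $P$ is transverse to $Q$ near $C$. Then an ambient isotopy makes $P$ transverse to $Q$ near $D$. It can be taken arbitrarily small, fixed near $C$, and supported in any neighbourhood of $P\cap D$.
\end{thm}

This holds in all dimensions; see also \cite[\S9.5]{FQ}. Smallness follows from the control on supports, by applying the theorem $\dim Y+1$ times, each time to a disjoint union of small closed sets. Restricting to open subsets of $Y$ gives the usual general position statements for compact locally flat discs.

\begin{thm}[Bing \cite{Bi}, Gluck \cite{Gl}]\label{thm:taming}
Let $J$ be a locally flat 1-dimensional submanifold of a smooth manifold of dimension at least three. Suppose that $J$ is smooth near a closed set $C$, and let $D\subset J$ be compact. Then an arbitrarily small ambient isotopy, fixed near $C$ and supported near $D$, makes $J$ smooth near $D$.
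\end{thm}

\begin{thm}[Kirby-Siebenmann {\cite[Essays III, IV]{KS}}, Quinn \cite{Q82}]\label{thm:handles}
If $n\geq5$ then $M$ has a handle decomposition, with the handles attached in order of index. An open manifold of dimension at least five which is homotopy equivalent to a complex of dimension at most three is smoothable. If $n=4$ then the complement of a point in $M$ is smoothable.
\end{thm}

\subsection{Handle skeleta}
It is convenient to describe handle attachments in terms of open sets.

\begin{definition}\label{def:handle}
Let $W'\subset W$ be open subsets of $M$ and let $k+q=n$. We say that $W$ is obtained from $W'$ by \emph{adding a $q$-handle} if there is an open set $T\subset W$, contained in a ball of $M$ and identified with $\R^k\times\R^q$, such that:
\begin{enumerate}[(H1)]
\item $\R^k\times\{|y|\leq3\}$ is closed in $W$;
\item every compact subset of $W\sm(\R^k\times0)$ is carried into $W'$ by an element of $G(T)$.
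\end{enumerate}
We call $\R^k\times0$ the \emph{cocore}.
\end{definition}

The interiors of consecutive stages of a handle decomposition are related in this way. One takes $T$ to be the interior of the union of the handle with a collar on its attaching region, and (H2) is achieved by pushing radially away from the cocore.

By a \emph{low handlebody} we mean a compact, locally flat, codimension zero submanifold of $M$ which is built from handles of index less than $n/2$.

\begin{lem}\label{lem:filtration}
There are open sets $W_0\subset\dots\subset W_r=M$ such that $W_0$ lies in a low handlebody, and each $W_j$ is obtained from $W_{j-1}$ by adding a handle of index at least $n/2$.
\end{lem}

\begin{proof}
For $n\geq5$ use a handle decomposition. Let $n=4$, choose a ball $B$ around a point $p$, and smooth $M\sm\{p\}$. Choose a compact, connected, smooth, codimension zero submanifold of $M\sm\{p\}$ whose interior contains $M\sm B$. Let $E\subset B$ be the closure of its complement. By smooth handle theory, $M$ is obtained from $E$ by attaching handles of index at least one, in order of index.

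By Theorem~\ref{thm:transversality} we can isotope $\partial B$, away from $E$, until it is transverse to the cores of the 1-handles. Thin these handles by an ambient isotopy, so that $\partial B$ meets each of them in finitely many cross-sections. Now $\overline B$ together with the 1-handles is a handlebody with handles of index zero and one. Take $W_0$ to be the interior of the union of $E$ and the 1-handles.
\end{proof}

\begin{lem}\label{lem:low}
Let $\nu$ be a conjugation-invariant norm on $G$. Then $\nu$ is bounded on each of the following sets:
\begin{enumerate}[(i)]
\item $G(\Int V)$, where $V$ is a low handlebody;
\item the set of all homeomorphisms supported in a finite disjoint union of balls;
\item a neighbourhood of $\Id$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $V'$ be the union of $V$ and an outer collar. By general position there is $\theta\in G(\Int V')$ with $\theta(V)\cap V=\emptyset$. In detail, a locally flat disc of dimension less than $n/2$ whose boundary misses $V$ can be moved off $V$ by an isotopy supported near $V$. To do so, take the handles of $V$ in order, make the disc miss the core, and push it radially off the handle. Apply this in turn to the cores of the handles of a second copy of $V$, thinning each handle once its core has been moved.

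Choose $c\in G$ with $c(V')\subset V$ and put $\psi=\theta c$. Then $\psi(V')\subset V'\sm V$, so the sets $\psi^i(V)$ are pairwise disjoint. As $G(\Int V)$ is perfect, (i) follows from Theorem~\ref{thm:BIP}.

Since $M$ is connected, any compact subset of a finite disjoint union of balls can be isotoped into one fixed ball. So (ii) follows from (i), and (iii) follows from (ii) and Theorem~\ref{thm:EK}(i).
\end{proof}

\section{Moving arcs through a smoothable skeleton}\label{sec:arcs}

An \emph{arc system} is a finite disjoint union of compact, locally flat arcs. The goal of this section is the following result. Note that the constant depends neither on the number of arcs nor on how they are embedded.

\begin{proposition}\label{prop:arcs}
Suppose that $\pi_1(M)$ is finite. There are a ball $B$ and a constant $C$ such that, for every arc system $\alpha\subset M$, there is $\varphi\in G$ with $|\varphi|\leq C$ and $\varphi(\alpha)\subset B$.
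\end{proposition}

\subsection{Passing to the smooth category}

\begin{lem}\label{lem:to_smooth}
There are a connected open set $N\subset M$ with $\pi_1(N)\cong\pi_1(M)$, a smooth structure on $N$, a compact set $K\subset N$ and a constant $C_1$ with the following property. Every arc system in $M$ is carried to a smooth arc system in $K$ by some $\varphi\in G$ with $|\varphi|\leq C_1$.
\end{lem}

\begin{proof}
Suppose that $n\geq5$. Let $K$ be the union of the handles of index at most two in a handle decomposition, and let $N$ be $K$ together with an open outer collar. This is smoothable by Theorem~\ref{thm:handles}. We go through the remaining handles in reverse order. Each has a cocore of dimension at most $n-3$, so by Theorem~\ref{thm:transversality} an element of $G(T)$ moves the arcs off the cocore. By (H2) another element of $G(T)$ moves them into the previous stage. The arcs end up in $\Int K$.

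If $n=4$, let $N=M\sm\{p\}$ with any smooth structure, and let $K$ be the complement of a small ball around $p$. A homeomorphism supported in a fixed larger ball moves the arcs off $p$ and then radially into $\Int K$.

In both cases we have used a fixed number of homeomorphisms, each supported in a fixed ball. Finally we smooth the arcs by a small homeomorphism, using Theorem~\ref{thm:taming}. The bound follows from Lemma~\ref{lem:basic}.
\end{proof}

\subsection{The smooth case}

\begin{lem}\label{lem:smooth_arcs}
Let $N$ be a connected smooth manifold without boundary, of dimension at least four and with finite fundamental group. Let $K\subset N$ be compact. There are balls $B,O_1,\dots,O_r$ in $N$ such that every smooth arc system in $K$ is carried into $B$ by an element of $G(O_r)\cdots G(O_1)$.
\end{lem}

\begin{proof}
Choose a complete Riemannian metric. Choose $\delta>0$ such that all metric balls of radius at most $10\delta$ centred within $\delta$ of $K$ are convex coordinate balls. The preimage $\wt K$ of $K$ in the universal cover $\wt N$ is compact. So there are points $\wt x_1,\dots,\wt x_r$ within $\delta$ of $\wt K$ whose open $\delta$-neighbourhoods cover $\wt K$. We may assume that their images $x_a\in N$ are distinct. Let $O_a$ be the ball of radius $4\delta$ about $x_a$.

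Whenever $a\neq b$ and $d(\wt x_a,\wt x_b)<3\delta$, join $\wt x_a$ to $\wt x_b$ by an arc of length less than $3\delta$. If the arcs are chosen generically, their projections form an embedded finite graph $\Gamma\subset N$. The inclusion of $\Gamma$ lifts to $\wt N$, and so it is null-homotopic. Shrink a maximal forest of $\Gamma$ into a small ball by an isotopy. The remaining edges are homotopic into that ball relative to their ends, and hence isotopic into it, since $\dim N\geq4$. Reversing these isotopies, we find a ball $B$ which contains $\Gamma$.

Now let $\alpha\colon L\to K$ be a smooth embedding of a finite union of intervals, and choose a lift $\wt\alpha$. Triangulate $L$ so finely that each edge has image of length less than $\delta$. Label each vertex $v$ by an index $a(v)$ with $d(\wt\alpha(v),\wt x_{a(v)})<\delta$. Then adjacent vertices either have equal labels or correspond to the two ends of an edge of $\Gamma$. So $v\mapsto x_{a(v)}$ extends to a simplicial map $\alpha'\colon L\to\Gamma$. Both $\alpha$ and $\alpha'$ send the closed star of $v$ into $O_{a(v)}$, and hence so does the geodesic homotopy $F$ from $\alpha$ to $\alpha'$.

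We perform this homotopy one label at a time. Let $\lambda_a\colon L\to[0,1]$ be the sum of the barycentric coordinates of all vertices labelled $a$, and put
\[
\alpha_a(y):=F\bigl(y,\lambda_1(y)+\dots+\lambda_a(y)\bigr).
\]
Then $\alpha_0=\alpha$ and $\alpha_r=\alpha'$. The maps $\alpha_{a-1}$ and $\alpha_a$ agree outside the support of $\lambda_a$, and both send some compact neighbourhood $L_a$ of this support into $O_a$.

By general position we can successively choose smooth embeddings $\beta_a$ approximating $\alpha_a$, with $\beta_0=\alpha$ and with $\beta_a=\beta_{a-1}$ outside $L_a$. We make the approximations so close that $\beta_{a-1}(L_a)\cup\beta_a(L_a)\subset O_a$ for all $a$, and $\beta_r(L)\subset B$. Since $O_a$ is convex, $\beta_{a-1}$ and $\beta_a$ are joined by a homotopy which moves only $L_a$, and moves it within $O_a$. In dimension at least four a generic such homotopy is an isotopy of embeddings of $L$. By isotopy extension there is $\varphi_a\in G(O_a)$ with $\varphi_a\beta_{a-1}=\beta_a$. The product $\varphi_r\cdots\varphi_1$ is as required.
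\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:arcs}]
Apply Lemma~\ref{lem:to_smooth} and then Lemma~\ref{lem:smooth_arcs}. The balls $O_a$ do not depend on the arc system, so Lemma~\ref{lem:basic} gives the bound.
\end{proof}

\section{Conjugacy classes are bounded}\label{sec:classes}

\begin{thm}\label{thm:classes}
If $\pi_1(M)$ is finite, then $\sup_{g\in G}|gfg^{-1}|<\infty$ for every $f\in G$.
\end{thm}

\begin{proof}
The elements $f$ for which the supremum is finite form a normal subgroup. Since $G$ is simple, it suffices to find one such $f\neq\Id$.

Fix a chart $\R^{n-1}\times\R\subset M$ and a flow $\Phi_t$ on $\R$, supported in $[-1,1]$, with $\Phi_1\neq\Id$. For a compactly supported continuous function $\lambda\colon\R^{n-1}\to\R$, define $f_\lambda\in G$ by
\[
f_\lambda(x,z)=\bigl(x,\Phi_{\lambda(x)}(z)\bigr).
\]
Then $f_{\lambda+\mu}=f_\lambda f_\mu$. Fix a function $\lambda$ which takes the value $1$, and let $f=f_\lambda$. Let $B$ and $C$ be as in Proposition~\ref{prop:arcs}. By Lemma~\ref{lem:basic} there are $\varepsilon>0$ and $C'$ such that $|h|\leq C'$ whenever $h\in G$ moves points by less than $\varepsilon$ or lies in $G(B)$.

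Now let $g\in G$. For $\delta>0$, consider the closed cubes of side $3\delta/2$ which are centred at points of $\delta\Z^{n-1}$ and meet the support of $\lambda$. Their interiors cover this support. Choose $\delta$ so small that $g(\Delta\times\{z\})$ has diameter less than $\varepsilon$ for each of these cubes $\Delta$ and each $z\in[-2,2]$. Sorting the centres modulo $2\delta\Z^{n-1}$ divides the cubes into $2^{n-1}$ families, and the cubes in each family are disjoint. Using a partition of unity we write $\lambda=\sum_j\lambda_j$, with $\lambda_j$ supported in the interiors of the cubes of the $j$-th family. Thus $f=\prod_jf_{\lambda_j}$. The factors depend on $g$, but their number does not.

Fix $j$. Let $\alpha$ be the union of the segments $\{x\}\times[-1,1]$, where $x$ runs over the centres of the cubes in the $j$-th family. Then $g(\alpha)$ is an arc system, so there is $\varphi\in G$ with $|\varphi|\leq C$ and $\varphi g(\alpha)\subset B$. Hence $(\varphi g)^{-1}(B)$ is a neighbourhood of $\alpha$.

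Squeezing the cubes towards their centres, we find $\rho\in G$ which carries the support of $f_{\lambda_j}$ into this neighbourhood. We can take $\rho$ to be supported in the tubes $\Delta\times[-2,2]$ and to preserve each slice $\Delta\times\{z\}$. By the choice of $\delta$, the map $g\rho g^{-1}$ moves points by less than $\varepsilon$. So $u:=\varphi\cdot g\rho g^{-1}$ satisfies $|u|\leq C+C'$, while
\[
u\,(gf_{\lambda_j}g^{-1})\,u^{-1}=(\varphi g\rho)\,f_{\lambda_j}\,(\varphi g\rho)^{-1}\in G(B).
\]
Therefore $|gf_{\lambda_j}g^{-1}|\leq2C+3C'$, and $|gfg^{-1}|\leq2^{n-1}(2C+3C')$.
\end{proof}

\section{One-parameter families of discs}\label{sec:families}

In this section $\pi_1(M)$ is arbitrary. Let $T\subset W$ be as in Definition~\ref{def:handle}, with cocore of dimension $k\leq n/2$. Put $\ell=n-k-1$ and write $T=\R^k\times\R\times\R^\ell$. For $s\in[0,2]$ let
\[
A_s:=\R^k\times\{s\}\times0,\qquad\text{and put}\qquad S:=\R^k\times[0,1]\times0.
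\]
These are closed subsets of $W$. A \emph{disc} is a set of the form $\gamma(A_s)$ with $\gamma\in G(W)$. For a disc $A$, let $\cH(A)$ be the group of time-one maps of compactly supported isotopies of $W$ which preserve the set $A$ at all times. We define $\cH(A,B)$ in the same way, using isotopies which preserve each of two discs $A$ and $B$. Our goal is the following factorisation.

\begin{thm}\label{thm:factorisation}
Every $g\in G(W)$ can be approximated arbitrarily closely by products $v_1hv_2h_0$. Here $h\in\cH(A_2)$ and $h_0\in\cH(A_0)$, and each of $v_1$ and $v_2$ is supported in a finite disjoint union of balls.
\end{thm}

\subsection{Marked discs and births}
A \emph{marked disc} is a coset $\gamma\cH(A_0)\in G(W)/\cH(A_0)$. It has an underlying disc $\gamma(A_0)$, which we denote by the same letter. The group $G(W)$ acts on marked discs, and the stabiliser of $B$ is $\cH(B)$. If two isotopies move $B$ through the same path of underlying discs, then they take it to the same marked disc.

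The graph in $\R^k\times[0,1]\times0$ of a compactly supported continuous function on $\R^k$ has a preferred marking. It is obtained from $A_0$ by a vertical push which depends continuously on the function. An isotopy which moves one graph to another through graphs respects these markings.

Fix a disc $A$. Suppose for now that $e:=2k+1-n$ is $0$ or $1$. Since $n\geq4$, we then have $2\leq k\leq n-2$. We use coordinates
\[
(x,u,w,z)\in\R^e\times\R^\ell\times\R^\ell\times\R=\R^n.
\]

\begin{definition}[Bridges and births]\label{def:birth}
Let $B$ be a marked disc. A \emph{bridge} for $(A,B)$ is an embedding in $W$ of the box $\{|x|,|u|,|w|\leq1,\ |z|\leq2\}$ which extends to a chart around the box in which
\[
A=\{w=0,\ z=0\},\qquad B=\{u=0,\ z=1\}.
\]
Its \emph{core} is the arc $\{x=u=w=0,\ 0\leq z\leq1\}$.

Let $\phi(x,w)$ be a smooth function with $|\phi|<2$ which equals $1$ near the boundary of the box. If $e=0$ we require $\phi(0)<0$. If $e=1$ we require that $\phi(\cdot,0)$ has exactly two zeros, both simple. A \emph{birth} is the time-one map $v$ of an isotopy, supported in the interior of the bridge, which moves $B$ through the graphs $\{u=0,\ z=1-t+t\phi(x,w)\}$. Its \emph{spine} is
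\[
\Delta_v:=\{u=w=0,\ \phi(x,0)\leq z\leq0\}.
\]
\end{definition}

For $e=1$ a birth is a finger move, and the spine is its Whitney disc. For $e=0$ it is a crossing change, and the spine is an arc.

\begin{definition}
For marked discs $B$ and $B'$ we write $B\leq B'$ if $B'=hvB$, where $h\in\cH(A)$ and $v$ is a possibly empty product of births in pairwise disjoint bridges for $(A,B)$. If $2k+1<n$ there are no births, and we take $v=\Id$. We write $B\approx B'$ if some $B''$ satisfies both $B\leq B''$ and $B'\leq B''$.
\end{definition}

Elements of $\cH(A)$ take bridges to bridges and conjugate births to births. So the relation $B\leq B'$ depends only on the $\cH(A)$-orbits of $B$ and $B'$.

\subsection{Reordering births and deaths}

\begin{lem}\label{lem:bridges}
Let $\beta$ be a bridge for $(A,B)$. In each statement below the isotopy can be supported in any given neighbourhood of $\beta$.
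\begin{enumerate}[(i)]
\item An element of $\cH(A,B)$ carries $\beta$ into any given neighbourhood of its core.
\item If $v$ is a birth in $\beta$, then an element of $\cH(A,vB)$ carries $\beta$ into any given neighbourhood of $\Delta_v$.
\item Let $\Delta\subset W$ be a compact set of dimension at most $n-2$ which meets each of $A$ and $B$ in a nowhere dense subset. Then an element of $\cH(A,B)$ carries $\beta$ off $\Delta$.
\end{enumerate}
\end{lem}

\begin{proof}
We work in the smooth structure given by the coordinates around $\beta$. For (i), flow along the vector field
\[
-x\partial_x-u\partial_u-w\partial_w+\zeta(z)\partial_z,
\]
where $\zeta$ vanishes on $[0,1]$ and points towards this interval elsewhere. It is tangent to $A$ and $B$, and it remains so when we cut it off outside the box.

For (ii), first reparametrise the $z$-intervals by diffeomorphisms which depend smoothly on $(x,w)$ and send $\phi(x,w)$ to $\phi(x,0)$. We take them to be the identity near $z=\pm2$ and whenever $w=0$. This does not change $A$ or $\Delta_v$, and now $vB=\{u=0,\ z=\phi(x,0)\}$. If $e=1$ then, in the $(x,z)$-rectangle, $\Delta_v$ is the bigon between the line $z=0$ and the curve $z=\phi(x,0)$. If $e=0$ it is the segment between the two corresponding points of the $z$-interval. Choose a vector field in the variables $(x,z)$ whose flow preserves both loci and compresses the rectangle, or interval, towards $\Delta_v$. Add $-u\partial_u-w\partial_w$ and cut off as before.

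For (iii), it suffices by (i) to move the core off $\Delta$. First slide its ends a little along $A$ and $B$, so that two short end segments miss $\Delta$. A closed set of dimension at most $n-2$ does not separate any connected open subset of $\R^n$ \cite[Chapter IV]{HW}. So the rest of the core can be approximated, relative to its ends, by a smooth arc which misses $\Delta$. A short homotopy to this arc avoids $A\cup B$. Since $n\geq4$, we can take it to be a smooth isotopy of the whole core. Extend it to an ambient isotopy supported away from $A\cup B$.
\end{proof}

\begin{proposition}\label{prop:equivalence}
The relation $\approx$ is an equivalence relation.
\end{proposition}

\begin{proof}
This is clear if $2k+1<n$. Otherwise it suffices to show that $\leq$ is transitive, and that any two marked discs lying above a given one have a common upper bound. Cores and spines have dimension at most $2\leq n-2$, and they meet the two discs in sets of dimension at most $1<k$. So Lemma~\ref{lem:bridges}(iii) applies to them.

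For transitivity, let $v$ be a product of births in disjoint bridges $\beta_i$ for $(A,B)$. Let $v'$ be a product of births in disjoint bridges $\beta'_j$ for $(A,vB)$. By Lemma~\ref{lem:bridges}(iii), some $h_1\in\cH(A,vB)$ moves all the $\beta'_j$ off the spines of $v$. By Lemma~\ref{lem:bridges}(ii), some $h_2\in\cH(A,vB)$ then moves all the $\beta_i$ off the $h_1(\beta'_j)$. Put $h=h_2^{-1}h_1$. The bridges $h(\beta'_j)$ are disjoint from the $\beta_i$, so they are also bridges for $(A,B)$. Hence $(hv'h^{-1})v$ is a product of births in disjoint bridges for $(A,B)$. It takes $B$ to $hv'vB$, and so $B\leq v'vB$.

Now let $v$ and $v'$ each be a product of births in disjoint bridges for $(A,B)$. By Lemma~\ref{lem:bridges}(iii) we can move the bridges of $v'$ off the cores of the bridges of $v$. By Lemma~\ref{lem:bridges}(i) we can then shrink the bridges of $v$ until the two systems are disjoint. This replaces $v$ and $v'$ by conjugates under $\cH(A,B)$, which does not change the $\cH(A)$-orbits of $vB$ and $v'B$. Now $vv'B=v'vB$ is a common upper bound.
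\end{proof}

\subsection{Sweeping across a strip}

\begin{definition}
A disc $A$ is in \emph{good position} if $A\cap S$ is compact and, near $S$, the disc coincides with $J\times\R^\ell$ for a smooth submanifold $J$ of $\R^k\times\R$. We also require that the critical points of the height $s$ on $J\cap S$ are non-degenerate and lie at distinct heights in $(0,1)$.
\end{definition}

Here $J$ has dimension $2k+1-n$. If this is negative then $J$ is empty, and if it is zero then every point of $J$ counts as critical.

Given a smooth, compactly supported function $\chi\colon\R^k\to[0,1]$ and $s\in[0,1]$, we write $D_s$ for the graph of $s\chi$ with its preferred marking. Thus $D_0$ is the trivial coset.

\begin{lem}\label{lem:sweep}
Suppose that $A$ is in good position and that $\chi=1$ near the projection of $A\cap S$ to $\R^k$. Then $D_0\approx D_1$ with respect to $A$.
\end{lem}

\begin{proof}
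Consider first a smooth path of graphs in $S$, all of them transverse to $J$. It is realised by a compactly supported smooth isotopy $f_t$ of $\R^k\times\R$ which is supported near $S$ and preserves $J$. We extend this to $W$ by $(c,u)\mapsto(f_{t\eta(u)}(c),u)$, where $\eta$ is a bump function with small support which equals $1$ near $0\in\R^\ell$. The extension preserves $A$. So the two ends of the path lie in the same $\cH(A)$-orbit.

It remains to pass a critical height $s_0$. Suppose that the critical point is a local minimum. Near it, $J$ projects to a smooth submanifold of $\R^k$. Hence there are local coordinates $(x,w)\in\R^e\times\R^\ell$ on $\R^k$, and small numbers $a,b>0$ with $4a^2<b$, such that
\[
A=\{w=0,\ s=s_0+x^2\}\quad\text{near}\quad\{|x|,|u|,|w|\leq a,\ |s-s_0|\leq b\}.
\]
If $e=0$ we read $x$ as $0$. We may assume that $\chi=1$ here, that $[s_0-b,s_0+b]\subset(0,1)$, and that $s_0$ is the only critical height in this interval. Choose $0<\delta<a^2/9$ and put
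\[
z=\frac{s_0+x^2-s}{x^2+\delta}.
\]
Then $A=\{w=0,\ z=0\}$ and $D_{s_0-\delta}=\{u=0,\ z=1\}$. Also $|z|\leq2$ implies $|s-s_0|<b$. After rescaling $x$, $u$ and $w$, we therefore have a bridge for $(A,D_{s_0-\delta})$.

Let $\rho(x,w)\in[0,1]$ be a bump function which vanishes near the boundary of the bridge and equals $1$ where $w=0$ and $|x|\leq2\sqrt\delta$. Raise $D_{s_0-\delta}$ to the graph $s=s_0-\delta+2\delta\rho$. In the coordinates of the bridge this is the graph of
\[
\phi=1-\frac{2\delta\rho}{x^2+\delta}.
\]
We have $|\phi|\leq1$, and $\phi(x,0)$ is negative exactly when $x^2<\delta$. If $e=1$ its only zeros are simple zeros at $x=\pm\sqrt\delta$. So this move is a birth. The linear path from the new graph to $D_{s_0+\delta}$ consists of graphs transverse to $J$. Hence $D_{s_0-\delta}\leq D_{s_0+\delta}$.

At a local maximum, reversing $s$ gives $D_{s_0+\delta}\leq D_{s_0-\delta}$. There are finitely many critical heights, so the lemma follows from Proposition~\ref{prop:equivalence}.
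\end{proof}

\subsection{Producing families from isotopies}
We now approximate an arbitrary element of $G(W)$ by a sequence of sweeps. This needs transversality only for one strip at a time, and not in families.

\begin{proof}[Proof of Theorem~\ref{thm:factorisation}]
Let $\epsilon(i)\in\{0,1\}$ be the parity of $i$. Apply Theorem~\ref{thm:EK}(i) to the cover $\{W\sm A_0,\ W\sm A_1\}$. Inserting identity factors if necessary, we get
\[
g=f_0f_1\cdots f_r,\qquad f_i\in G(W\sm A_{\epsilon(i)}),\qquad r\text{ even}.
\]
Choose a compact set $K\subset W$ whose interior contains the supports of the isotopies defining the $f_i$. Choose $\chi$ equal to $1$ near the projection of $K\cap S$. Then $D_\epsilon\cap K\subset A_\epsilon$ for $\epsilon=0,1$. So every element of $G(\Int K\sm A_\epsilon)$ fixes the marked disc $D_\epsilon$.

Put $g_{-1}=\Id$. We inductively construct arbitrarily small $p_i\in G(\Int K\sm A_{\epsilon(i)})$ such that, for $g_i:=g_{i-1}f_ip_i$, the disc $g_i^{-1}(A_2)$ is in good position. The disc $A_2$ misses $S$, so it is in good position to begin with.

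For the inductive step let $P=f_i^{-1}g_{i-1}^{-1}(A_2)$. Then $P\cap S$ is a compact subset of $\Int K$. Near $A_{\epsilon(i)}$ the disc $P$ agrees with $g_{i-1}^{-1}(A_2)$, so there it already has the required form. Apply Theorem~\ref{thm:transversality} in $T$, with
\[
Q=\R^k\times\R\times0,\qquad C=A_{\epsilon(i)},\qquad D=S.
\]
This arranges that $P=J\times\R^\ell$ near $S$, with $J$ locally flat of dimension at most one. By Theorem~\ref{thm:taming} and smooth general position, a small isotopy of $Q$ fixed near $A_{\epsilon(i)}$ makes $J$ smooth near $S$, with generic height function. We extend it to $W$ as in the proof of Lemma~\ref{lem:sweep}. Let $p_i^{-1}$ be the composite of these perturbations.

By Lemma~\ref{lem:sweep} we have $D_0\approx D_1$ with respect to $g_i^{-1}(A_2)$. Equivalently, $g_iD_0\approx g_iD_1$ with respect to $A_2$. Moreover $g_iD_{\epsilon(i)}=g_{i-1}D_{\epsilon(i)}$. So with respect to $A_2$ we have
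\[
D_0=g_0D_0\approx g_0D_1=g_1D_1\approx g_1D_0=g_2D_0\approx\dots\approx g_{r-1}D_0=g_rD_0.
\]
By Proposition~\ref{prop:equivalence}, $D_0\approx g_rD_0$. This means that $h_1vD_0=h_2v'g_rD_0$, where $h_1,h_2\in\cH(A_2)$ and each of $v$ and $v'$ is supported in the interiors of finitely many disjoint bridges. The stabiliser of $D_0$ is $\cH(A_0)$, so
\[
g_r=(v')^{-1}\,(h_2^{-1}h_1)\,v\,h_0\qquad\text{for some }h_0\in\cH(A_0).
\]
Finally, $g_r$ is as close to $g$ as we like, provided that the $p_i$ are small enough.
\end{proof}

\section{Reduction to the handle skeleton}\label{sec:proofs}

\begin{proposition}\label{prop:removal}
Let $\nu$ be a conjugation-invariant norm on $G$, and let $W$ be obtained from $W'$ by adding a handle of index at least $n/2$. If $\nu$ is bounded on $G(W')$, then it is bounded on $G(W)$.
\end{proposition}

\begin{proof}
We keep the notation of Section~\ref{sec:families}. By (H2), every element of $G(W\sm A_0)$ is conjugate to an element of $G(W')$. The same is true for $G(W\sm A_2)$. Indeed, given a compact subset of $W\sm A_2$, an element of $G(T)$ moves $A_0$ off it, by pushing a large compact part of $A_0$ vertically onto $A_2$. So $\nu$ is bounded on $G(W\sm A_s)$ for $s=0,2$.

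Let $h_t$ be a compactly supported isotopy of $W$ which preserves $A_s$, where $s=0$ or $2$. By Theorem~\ref{thm:EK}(ii) it agrees near $A_s$ with an isotopy $h'_t$ which has compact support in $T$. Then $h'_1$ is supported in a ball, and $(h'_1)^{-1}h_1\in G(W\sm A_s)$. By Lemma~\ref{lem:low}(ii), $\nu$ is therefore bounded on $\cH(A_0)$ and on $\cH(A_2)$.

By Theorem~\ref{thm:factorisation} and Lemma~\ref{lem:low}(ii), $\nu$ is bounded on a dense subset of $G(W)$. By Lemma~\ref{lem:low}(iii) it is bounded on all of $G(W)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:norms}]
Take $W_0\subset\dots\subset W_r=M$ as in Lemma~\ref{lem:filtration}. A conjugation-invariant norm is bounded on $G(W_0)$ by Lemma~\ref{lem:low}(i). Now apply Proposition~\ref{prop:removal} $r$ times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $\pi_1(M)$ is finite. By Theorem~\ref{thm:classes}, the formula
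\[
\nu(f):=\sup_{g\in G}|gfg^{-1}|
\]
takes finite values, and so it defines a conjugation-invariant norm. This norm is bounded by Theorem~\ref{thm:norms}. Since $|f|\leq\nu(f)$, Lemma~\ref{lem:basic} shows that $G$ is coarsely bounded.

The converse is a point-pushing argument, as in \cite{MR}. Suppose that $|f|\leq C$ for all $f\in G$. The lifts of $B_1,\dots,B_m$ form a locally finite cover of the universal cover $\wt M$ by relatively compact sets. Each element of $G(B_i)$ has a lift which preserves every lift of $B_i$ and is the identity elsewhere. Fix lifts $\wt x$ and $\wt y$ of two distinct points $x,y\in M$. It follows that there is a compact set $Z\subset\wt M$ such that every $f\in G$ has a lift sending both $\wt x$ and $\wt y$ into $Z$.

Let $\gamma$ be a deck transformation. Pushing $y$ around a suitable loop in $M\sm\{x\}$ gives an element of $G$ with a lift which fixes $\wt x$ and sends $\wt y$ to $\gamma\wt y$. So there is a deck transformation $\gamma'$ with $\gamma'\wt x\in Z$ and $\gamma'\gamma\wt y\in Z$. There are only finitely many possibilities for $\gamma'$ and for $\gamma'\gamma$. Hence $\pi_1(M)$ is finite.
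\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Distortion}
We use the following lemma. The argument is a variant of those in \cite{CF,LRM}.

\begin{lem}\label{lem:swindle}
Let $B$ be a ball and let $h_1,h_2,\dots\in G(B)$. There are three elements of $G$ in which each $h_i$ is a word of length at most $4i+4$.
\end{lem}

\begin{proof}
Choose strictly larger concentric balls $B\subset B'\subset B''$. Choose $\tau\in G(B')$ such that the sets $\tau^j(B)$, for $j\geq0$, are disjoint and converge to a point. Choose $\sigma\in G(B'')$ with the same property for $B'$. The infinite products
\[
u_i=\prod_{j\geq0}\tau^jh_i\tau^{-j},\qquad F=\prod_{i\geq1}\sigma^iu_i\sigma^{-i}
\]
define elements of $G$, because in each product the supports are disjoint and their diameters tend to zero. The map $\sigma^{-i}F\sigma^i$ agrees with $u_i$ on $B'$, and $\tau$ is supported in $B'$. Hence
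\[
[\sigma^{-i}F\sigma^i,\tau]=u_i\tau u_i^{-1}\tau^{-1}=h_i.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:distortion}]
By Theorem~\ref{thm:main} there is an integer $c$ with $G=\bigl(G(B_1)\cdots G(B_m)\bigr)^c$. Write each $f_i$ as such a product of $cm$ factors, and apply Lemma~\ref{lem:swindle} to the sequence of factors in each position. We obtain $3cm$ elements in which $f_i$ has length at most $cm(4i+4)\leq8cmi$.

Taking $f_i=f^{i^2}$ shows that any $f$ of infinite order is distorted. Suppose that $G$ acts isometrically with an unbounded orbit $G\cdot x$. Then we can choose $f_i$ with $d(x,f_ix)\geq i^2$. This is impossible, since the bound on word length forces $d(x,f_ix)$ to grow at most linearly.
\end{proof}

\subsection{The full homeomorphism group}
If a Polish group is generated by an open, coarsely bounded set, then its quasi-isometry type is that of the corresponding word metric \cite{Ros}.

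\begin{proof}[Proof of Corollary~\ref{cor:qi}]
The subgroup $G$ is open in $\Homeo(M)$, and it is coarsely bounded by Theorem~\ref{thm:main}. Take a finite symmetric generating set of $\pi_0\Homeo(M)$ which contains the identity. Its preimage is a finite union of cosets of $G$, so it is an open, coarsely bounded generating set of $\Homeo(M)$. With respect to these two generating sets, the quotient map changes distances by at most one.

For a closed, simply-connected 4-manifold $X$, the orientation-preserving mapping classes form a subgroup of index at most two. It is isomorphic to the finitely generated group $\Aut(H_2(X),\lambda_X)$, by work of Freedman, Perron and Quinn \cite{Fr,Pe,Q86}; see also \cite{GGHKP}.
\end{proof}

\end{document}
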